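# Gapless excitations of the Haldane–Rezayi state on the disk and the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edge excitations of the Haldane–Rezayi state are usually identified with the zero-energy states of the hollow-core Hamiltonian. We prove that these states do not exhaust the low-energy spectrum, at any filling factor $1/q$ with $q$ even. For a disk of $N$ electrons, the sector with spin 1 and one unit of added angular momentum contains no zero-energy state. Its lowest energy is nevertheless $O(N^{-1/4}\ln^8N)$, for all even $N$ outside a set of density zero. On a torus of bounded aspect ratio at filling $1/q$, the gap above the $5q$ ground states for even $N$ is $O(N^{-1}\ln^2N)$. For odd $N$ there are at least $cNE/\ln^3N$ levels below any energy $E\le1$. The proofs apply to the untruncated interaction and assume neither conformal field theory nor plasma screening. Two appendices contain the counting of zero-energy states and a norm estimate.

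## I. INTRODUCTION

Many trial quantum Hall states are annihilated by a positive short-range Hamiltonian, whose other zero-energy states describe edge excitations and quasiholes. Milovanović and Read [1] constructed all such states on the disk and the cylinder for the Pfaffian [2], Haldane–Rezayi (HR) [3] and 331 states, and obtained the edge theories from them. Read and Rezayi [4] extended the counting to the sphere and the torus (see also [5]). It was later carried over to clustered states [6].

This construction gives the whole low-energy Hilbert space only if the rest of the spectrum stays away from zero as the system grows. For the Laughlin state at filling $1/3$, a uniform gap has recently been proved [7,8]. Seidel and Tang [9] have proved one for the bosonic Pfaffian Hamiltonian and announced one for its fermionic counterpart.

The HR state is expected to behave differently, although at $q=2$ its Hamiltonian is just the Laughlin pseudopotential $V_1$ acting on electrons with spin. Read and Green [10] argued from BCS theory that it lies at a phase transition. Read [11] argued that a gapped spin-singlet fluid must have an SU(2) current algebra at its edge, which the theory of Ref. [1] lacks. Gapless modes have been found in the thin-torus limit [12]. Crépel, Regnault and Estienne [13] found numerically a diverging correlation length on the cylinder, but could not see the gap close clearly on the torus. To our knowledge, no proof has been given that the gap closes in the two-dimensional limit.

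In this paper we give such a proof, with explicit rates. Fix an even $q\ge2$ and let the number $N$ of electrons be large. Throughout, $c$ and $C$ are positive constants that may change from line to line. They depend only on $q$, the pseudopotentials and, on the torus, a bound on the aspect ratio. Our results are the following.

**(i)** In the plane, with $N$ even, let $\epsilon_N$ be the lowest energy with total spin $S=1$ and angular momentum one unit above the HR state. Then
$$0<\epsilon_N\le C\,N^{-1/4}\ln^8N, \tag{1.1}$$
with at most $CN_1/\ln N_1$ exceptions among the even $N\le N_1$. For every large $N$, the infimum of the positive spectrum in the plane obeys the same upper bound.

**(ii)** On a rectangular torus with $N_\phi=qN$ flux quanta and $N$ even, the lowest positive eigenvalue obeys
$$\Delta_N\le C\,N^{-1}\ln^2N. \tag{1.2}$$

**(iii)** On a rectangular torus with $N_\phi=qN$ and $N$ odd, exactly $2q$ eigenvalues vanish, while the number of eigenvalues below $E$ obeys
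$$\mathcal N(E)\ge c\,NE/\ln^3N\qquad(0<E\le1). \tag{1.3}$$

Result (i) exhibits a low-lying state that is missing from the edge spectrum of Ref. [1], where spin 1 first appears three units above the ground state. Up to logarithms, (ii) and (iii) are the level spacing and the density of states of a band that touches zero quadratically, as predicted in Ref. [10].

Several ideas in the proofs come from earlier work. The physical reason for (i) is Read's argument [11]. Result (ii) is of Lieb–Schultz–Mattis type [14], and its determinant argument is adapted from the index theorem of Bachmann, Bols, De Roeck and Fraas [15] for gapped lattice systems. Our observation is that the HR degeneracy would give this index the value $5/2$. Dressed charges go back to quasi-adiabatic continuation [16]. The use of Chebyshev polynomials to gain a square root in frustration-free systems follows Gosset and Huang [17]; see Ref. [18] for applications to gapless lattice models. Their argument is for finite-range interactions, so we replace it by an imaginary-time estimate that holds in a Landau level.

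That estimate is derived in §II. We prove (i) in §III, and (ii) and (iii) in §IV. Appendix A proves what we need about the zero-energy states. Appendix B bounds the occupation of the outermost orbital of the disk.

## II. LOCALITY OF THE HOLLOW-CORE HAMILTONIAN

### A. The Hamiltonian and its zero-energy states

We consider spin-1/2 fermions in the lowest Landau level (LLL), with the magnetic length set to 1. The hollow-core Hamiltonian is [3,4]
$$H=\sum_{i<j}\sum_l V_l\,\mathcal P_l^{ij}, \tag{2.1}$$
where $\mathcal P_l^{ij}$ projects onto relative angular momentum $l$. Here $V_l>0$ for $l=q-1$ and for $0\le l\le q-3$, and all other $V_l$ vanish.

Resolving the center of mass of each pair into coherent states gives
$$H=\int d^2u\,h(u),\qquad h(u)=\sum_\alpha T_\alpha^\dagger(u)T_\alpha(u). \tag{2.2}$$
The index $\alpha$ takes finitely many values. The operator $T_\alpha(0)$ is quadratic in the annihilators of the orbitals $z^me^{-|z|^2/4}$ with $m<q$, and $T_\alpha(u)$ is its magnetic translate. In particular, all the $T_\alpha(u)$ commute. On the torus each orbital is summed over its translates by the periods, which gives the usual periodic pseudopotential, and $|u-v|$ denotes distance on the torus. We write $H_U=\int_U d^2u\,h(u)$.

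A state has zero energy if and only if every $T_\alpha(u)$ annihilates it. For even $N$, the HR state in the plane has the polynomial part
$$\Psi_N=\det\!\Big[\frac1{(z_i^\uparrow-z_j^\downarrow)^2}\Big]\prod_{i<j}(z_i-z_j)^q. \tag{2.3}$$
We denote by $\Delta M$ the angular momentum relative to this state. Two facts are needed. They were obtained in Refs. [1,4], and Appendix A proves both.

(Z1) In the plane, with $N$ even, every zero-energy state with $S\ge1$ has $\Delta M\ge3$. In particular, $\Psi_N$ is a singlet.

(Z2) On the torus with $N_\phi=qN$, there are exactly $5q$ zero-energy states for even $N$, all with $S^z=0$. For odd $N$ there are $q$ with $S^z=\frac12$, $q$ with $S^z=-\frac12$, and no others.

Let $\psi_\sigma(u)$ be the LLL field operator, and define the spin densities
$$s(u)=\psi_\uparrow^\dagger\psi_\uparrow-\psi_\downarrow^\dagger\psi_\downarrow,\qquad s^+(u)=\psi_\uparrow^\dagger\psi_\downarrow=s^-(u)^\dagger .$$
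These operators and the $T_\alpha(u)$ are bounded, because the norm of a fermion annihilator is the $L^2$ norm of its orbital. Each commutator among them produces an overlap of two orbitals, which decays as a Gaussian. Thus
$$\|[T_\alpha(u),T^\dagger_\beta(v)]\|\le Ce^{-c|u-v|^2},\qquad \|[T_\alpha(v),[h(u),s(w)]]\|\le Ce^{-c|u-w|^2-c|u-v|^2}, \tag{2.4}$$
and similarly for the other commutators. The same bounds hold with $s(w)$ replaced by the occupation number of a Landau-gauge orbital, if distances are measured perpendicular to that orbital.

It is convenient to embed the LLL Fock space in the Fock space over all square-integrable orbitals. An operator is *supported* in $U$ if it is built from orbitals that vanish outside $U$. An even operator commutes with every operator of disjoint support. To *cut off* an operator at distance $r$ means to set each of its orbitals to zero beyond distance $r$ from its center (or center line). This changes each of the elementary operators above by at most $Ce^{-cr^2}$. Cut-off operators serve only to estimate norms and commutators.

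### B. A light cone in imaginary time

For a set $A$ and a state $\Phi$ of fixed particle number, define
$$\|\Phi\|_A=\sum_\alpha\int d^2u\;e^{\operatorname{dist}(u,A)}\,\|T_\alpha(u)\Phi\| .$$
This measures how far from $A$ the zero-energy conditions are violated. Put $\Phi_t=e^{-tH}\Phi$. Since the $T$'s commute,
$$(\partial_t+H)\,T_\alpha(u)\Phi_t=-\sum_\beta\int d^2v\,[T_\alpha(u),T_\beta^\dagger(v)]\,T_\beta(v)\Phi_t .$$
As $H\ge0$, the bounded function $a(u,t)=\sum_\alpha\|T_\alpha(u)\Phi_t\|$ therefore satisfies
$$a(u,t)\le a(u,0)+C\int_0^tdt'\int d^2v\;e^{-c|u-v|^2}a(v,t').$$
We iterate this inequality, as in the proof of the Lieb–Robinson bound [19], and use $\operatorname{dist}(u,A)\le|u-v|+\operatorname{dist}(v,A)$. The result is $\|\Phi_t\|_A\le e^{Ct}\|\Phi\|_A$.

Now let $U$ contain every point within distance $\ell$ of $A$. Then $\|(H-H_U)\Phi_t\|\le Ce^{-\ell}\|\Phi_t\|_A$, and Duhamel's formula gives
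$$\|(e^{-tH}-e^{-tH_U})\Phi\|\le Ct\,e^{Ct-\ell}\,\|\Phi\|_A . \tag{2.5}$$

### C. Local filters

Given $0<E\le1$ and $\lambda\ge1$, let $n=\lceil(\lambda+2)/\sqrt E\,\rceil$. With $\mathsf T_n$ the Chebyshev polynomial, define
$$p(y)=\frac{\mathsf T_n(e^Ey)}{\mathsf T_n(e^E)},\qquad G(x)=\frac{[1-p(e^{-x})]^2}{x},\qquad F(x)=1-xG(x).$$
We have $p(1)=1$ and $|p|\le1$ on $[0,1]$, so $|p'|\le2n^2$ there by Markov's inequality. Since $e^E\ge\cosh\sqrt E$, we also have $|p|\le2e^{-n\sqrt E}$ on $[0,e^{-E}]$. Hence, for $x\ge0$,
$$F(0)=1,\quad G(0)=0,\quad|F|\le3,\quad|G|\le4n^2,\quad|F(x)|\le e^{-\lambda}\ \text{ for }x\ge E. \tag{2.6}$$

The absolute values of the coefficients of $p$ sum to at most $6^n$. We can therefore write
$$F(x)=\sum_{j=0}^{2n}c_je^{-jx},\qquad G(x)=\sum_{j=0}^{2n}c_j\int_0^jdt\,e^{-tx},\qquad\sum_j|c_j|\le e^{Cn}. \tag{2.7}$$
Choose $\ell=C_0n$ with $C_0$ a large constant, so that
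$$\lambda\le\ell\le C\lambda/\sqrt E .$$
Whenever $U$ contains the $\ell$-neighborhood of $A$, (2.5) and (2.7) give
$$\|(F(H)-F(H_U))\Phi\|+\|(G(H)-G(H_U))\Phi\|\le e^{-\lambda}\|\Phi\|_A. \tag{2.8}$$

Cutting off $H_U$ at distance $r$ leaves it positive. By (2.7) and Duhamel's formula, this changes $F(H_U)$ and $G(H_U)$ by at most $|U|e^{Cn-cr^2}$, where $|U|$ is the area. For $C_0$ large enough and a smaller $c$, we conclude that
$$\text{the change is at most }\ |U|e^{-cr^2}\le|U|e^{-\lambda}\quad\text{for }r\ge\ell. \tag{2.9}$$
No gap has been assumed so far. We write $D(u)$ for the disk of radius $\ell$ about $u$.

## III. EDGE STATES OF A DISK

Let $N$ be even and let $\Psi$ be the normalized HR state. Its outermost occupied orbital has angular momentum $m=q(N-1)-2$ and radius $R=\sqrt{2m}$. Let $\nu_N$ be the mean occupation of this orbital by up spins. We will show that, for a suitable constant $C_2$ and large $N$,
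$$\epsilon_N\ge E\equiv C_2N^{-1/4}\ln^8N\quad\Longrightarrow\quad\nu_N\le e^{-\ln^2N}. \tag{3.1}$$
Appendix B shows that so small an occupation is rare.

Assume the left side of (3.1). We use the filters with this $E$ and with
$$\lambda=C_1J\ln N,\qquad J=\lceil\ln^2N\rceil .$$
The constant $C_1$ will be fixed first, and then $C_2$. For large $N$ we have $E\le1$ and $J\le\ell\le\sqrt N$.

### A. A dressed spin dipole

Take a unit vector $\mathbf e$ and a fixed smooth function $\chi$ that equals 1 on $[0,1]$ and vanishes beyond 2. Define
$$f(w)=(\mathbf e\cdot w)\,\chi(|w|/R),\qquad X=\int d^2w\,f(w)s(w).$$
Then $|\nabla f|\le C$, and $X\Psi$ is a sum of states with $S=1$ and $\Delta M=\pm1$.

Multiplication by $(\sum_iz_i)^2$ is injective and commutes with $H$ and with the spin. Every spin-1 eigenvalue at $\Delta M=-1$ therefore also occurs at $\Delta M=+1$. Thus $H\ge E$ in both sectors, and $\|F(H)X\Psi\|\le N^Ce^{-\lambda}$.

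Now define
$$K(u)=\big[G(H_{D(u)}),[h(u),X]\big],\qquad\bar X=X-\int_{|u|\le3R}d^2u\,K(u).$$
The operator $\bar X$ is Hermitian and conserves $S^z$. Since $G(0)=0$, we have $K(u)\Psi=G(H_{D(u)})[h(u),X]\Psi$.

By (2.4), $\|[h(u),X]\Psi\|_{\{u\}}\le N^C$, so (2.8) allows us to replace $H_{D(u)}$ by $H$. The region $|u|>3R$ contributes only $O(e^{-cN})$ to $[H,X]$. Up to an error $N^Ce^{-\lambda}$, the vector $\bar X\Psi$ is therefore $X\Psi-G(H)HX\Psi=F(H)X\Psi$. Hence
$$\|\bar X\Psi\|\le N^Ce^{-\lambda}. \tag{3.2}$$

Because $h(u)$ commutes with $\int d^2w\,s(w)=2S^z$, we also have
$$[h(u),X]=\int d^2w\,[f(w)-f(u)]\,[h(u),s(w)]. \tag{3.3}$$
This has norm at most $C$, so $\|K(u)\|\le C\ell^2$.

### B. Decay of the electron propagator

We next show that $\bar X$ measures the position of a hole. Fix a point $x$ with $|x|=R$, set $K(u)=0$ for $|u|>3R$, and let
$$Y=\bar X-2f(x)S^z=\int d^2u\,\big\{[f(u)-f(x)]\,s(u)-K(u)\big\}. \tag{3.4}$$
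In this subsection, norms are taken on states with at most $N$ particles. Thus $\|Y\|\le N^C$.

Let $\tilde Y$ be obtained by restricting $w$ in (3.3) to $D(u)$ and cutting off all orbitals at distance $\ell$. Then $\|Y-\tilde Y\|\le N^Ce^{-\lambda}$. For the terms $K(u)$ this follows from (2.9). For the one-body term, whose coefficient is bounded by $CR$, it follows from Schur's test on the one-particle kernel. The integrand of $\tilde Y$ at $u$ is even, is supported within $2\ell$ of $u$, and has norm at most $C(|u-x|+\ell^2)$.

Let $B_0$ be $\psi_\uparrow(x)$ cut off at distance $\ell$, and let $B_{j+1}=[\tilde Y,B_j]$. By induction, $B_j$ is supported within $(4j+1)\ell$ of $x$. For $j<J$, only points with $|u-x|\le4J\ell$ contribute to the commutator. Each step therefore multiplies the norm by at most $C(J\ell)^2(J\ell+\ell^2)$, and
$$\|B_j\|\le\beta^j\quad(j\le J),\qquad\beta=CJ^2\ell^4 .$$

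Since $Y\Psi=\bar X\Psi$, Eq. (3.2) gives
$$YB_j\Psi=B_{j+1}\Psi+B_j\tilde Y\Psi+(Y-\tilde Y)B_j\Psi=B_{j+1}\Psi+O(\beta^jN^Ce^{-\lambda}).$$
After $J$ steps, $Y^J\psi_\uparrow(x)\Psi=B_J\Psi+O(N^{CJ}e^{-\lambda})$. We fix $C_1$ so that this error is at most 1. The state $\psi_\uparrow(x)\Psi$ has $2S^z=-1$, so
$$\big\|(\bar X+f(x))^J\psi_\uparrow(x)\Psi\big\|\le2\beta^J. \tag{3.5}$$

Take two points $x\ne x'$ on the circle of radius $R$, and choose $\mathbf e$ along $x-x'$. Then $f(x)-f(x')=|x-x'|$. Let $\Pi$ project onto the part of the spectrum of $\bar X$ at distance at least $|x-x'|/2$ from $-f(x)$. The rest of the spectrum is at least that far from $-f(x')$.

By (3.5) at $x$ and at $x'$, both $\Pi\psi_\uparrow(x)\Psi$ and $(1-\Pi)\psi_\uparrow(x')\Psi$ have norm at most $2(2\beta/|x-x'|)^J$. It follows that
$$|x-x'|^J\,\big|\langle\Psi|\psi^\dagger_\uparrow(x)\psi_\uparrow(x')|\Psi\rangle\big|\le4(2\beta)^J. \tag{3.6}$$

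### C. Occupation of the outermost orbital

Let $\hat n_j$ count the up spins in the orbital of angular momentum $j$. By rotational invariance,
$$\langle\psi^\dagger_\uparrow(R)\psi_\uparrow(Re^{i\theta})\rangle=\frac1{2\pi}\sum_{j=0}^m\langle\hat n_j\rangle\,\frac{e^{-m}m^j}{j!}\,e^{ij\theta}.$$
Multiply this by $(1-e^{-i\theta})^J$. Because the sum stops at $j=m$, the coefficient of $e^{im\theta}$ is unchanged, and it is at least $c\nu_N/\sqrt N$. By (3.6), the product is bounded by $4(2\beta/R)^J$ for every $\theta$. Hence
$$\nu_N\le C\sqrt N\,(2\beta/R)^J .$$
With $C_1$ fixed, we have $\beta\le CE^{-2}\ln^{16}N=C\sqrt N/C_2^2$. For $C_2$ large this gives $2\beta/R\le e^{-2}$, which proves (3.1).

Appendix B establishes
$$\sum_{N\le N_1,\ N\text{ even}}\ln(1/\nu_N)\le CN_1\ln N_1. \tag{3.7}$$
All terms are nonnegative. Each $N\ge\sqrt{N_1}$ with $\nu_N\le e^{-\ln^2N}$ contributes at least $\frac14\ln^2N_1$, so there are at most $CN_1/\ln N_1$ such values. This gives the upper bound in (1.1). The sector is finite-dimensional, so $\epsilon_N>0$ by (Z1).

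Finally, the planar spectrum for $N$ electrons is contained in that for $N+1$. Indeed, adding an electron in an orbital whose angular momentum tends to infinity turns an eigenstate into a sequence of approximate eigenstates of the same energy. For large $N$, the interval $[N/2,N]$ contains an even number for which (1.1) holds. This completes the proof of (i).

## IV. LOW-LYING STATES ON A TORUS

Let the torus have periods $L_1$ and $iL_2$, with $L_1L_2=2\pi N_\phi$ and $N_\phi=qN$. Both lengths are of order $\sqrt N$.

### A. Even particle number

Write $L=L_2$ and $y=\operatorname{Im}u$. The Landau-gauge orbitals are centered on the lines $y_j=jL/N_\phi$, and $\hat n_j$ now counts the up spins in orbital $j$. The magnetic translation $\mathcal T$ by $iL/N_\phi$ commutes with $H$ and takes $\hat n_j$ to $\hat n_{j+1}$.

We work in the sector $N_\uparrow=N_\downarrow=N/2$, and $P$ denotes the projection onto its zero-energy states. By translation invariance and (Z2),
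$$\operatorname{Tr}P\hat n_1=5q\cdot\frac{N/2}{qN}=\frac52. \tag{4.1}$$
We will show that a gap larger than (1.2) would force this trace to be close to an integer.

Use the filters with $E=\min(\Delta_N,1)$ and $\lambda=C_3\ln N$. Suppose, for a contradiction, that
$$\ell\le b\equiv L/100. \tag{4.2}$$
The sign $\approx$ will mean equality in norm up to $N^Ce^{-c\lambda}$, with constants independent of $C_3$. In particular, $F(H)\approx P$.

*Dressed charges.* Let $Q(y',y'')$ be the sum of the $\hat n_j$ with $y'<y_j\le y''$, and let $Q=Q(0,L/2)$. Each $h(u)$ conserves $N_\uparrow$. It also commutes, up to $Ce^{-cb^2}$, with every $\hat n_j$ at distance at least $b$ from $u$. Hence $[H,Q]\approx I_-+I_+$, where
$$I_-=\big[H_{\{|y|\le b\}},\,Q(0,2b)\big],\qquad I_+=\big[H_{\{|y-L/2|\le b\}},\,Q(\tfrac L2-2b,\tfrac L2)\big].$$
Define the Hermitian operators
$$K_-=\big[G(H_{\{|y|\le2b\}}),\,I_-\big],\qquad K_+=\big[G(H_{\{|y-L/2|\le2b\}}),\,I_+\big].$$

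For a normalized zero-energy state $\Psi$, (2.4) gives $\|I_-\Psi\|_{\{|y|\le b\}}\le N^C$, and similarly for $I_+$. Using $G(0)=0$ and (2.8), we find
$$(Q-K_--K_+)P\approx QP-G(H)HQP=F(H)QP\approx PQP .$$
Thus the Hermitian operator $Q-K_--K_+$ commutes approximately with $P$.

Moving the lower cut by one orbital shows the same for $Q-\hat n_1-K_-'-K_+$, where $K'_-=\mathcal TK_-\mathcal T^\dagger$. Interpolating between the two, we obtain for $0\le t\le1$
$$[\bar Q_t,P]\approx0,\qquad\bar Q_t=Q-K_--K_+-tB,\qquad B=\hat n_1+K'_--K_-. \tag{4.3}$$
Since $\mathcal T$ commutes with $P$, we have $\operatorname{Tr}PB=\operatorname{Tr}P\hat n_1$ exactly.

*Separating the two cuts.* Write $\bar Q_t=W_t+Q_0+W_+$, where
$$W_t=Q(0,\tfrac L8)-K_--tB,\qquad Q_0=Q(\tfrac L8,\tfrac{3L}8),\qquad W_+=Q(\tfrac{3L}8,\tfrac L2)-K_+ .$$
The $\hat n_j$ commute exactly, and each $K$ is built from orbitals centered within $3b$ of its cut. Cutting off at distance $b$ and using (2.9), we see that $W_t$, $Q_0$ and $W_+$ commute approximately with one another. Likewise, $Q_0$ and $W_+$ commute approximately with $B$.

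Put $V_t=e^{2\pi iW_t}$ and $V_+=e^{2\pi iW_+}$. Since $e^{2\pi iQ_0}=1$, we have $V_+V_t\approx e^{2\pi i\bar Q_t}$. This product therefore commutes approximately with $P$.

We claim that $V_t$ alone approximately preserves the range of $P$. For a normalized $\Psi$ in that range,
$$\|T_\alpha(v)V_t\Psi\|\le2\pi\|[T_\alpha(v),W_t]\| .$$
By the Gaussian bound in (2.9), $\|V_t\Psi\|_A\le N^C$ for the strip $A=\{-5b\le y\le L/8+2b\}$. Let $U$ be the $b$-neighborhood of $A$. Then (2.8) gives
$$PV_tP\approx F(H)V_tP\approx F(H_U)V_tP .$$
The strip $U$ is more than $L/5$ from all the orbital centers in $W_+$, so $F(H_U)$ commutes approximately with $V_+$. Also $PF(H_U)=P$. Consequently
$$(PV_+P)(PV_tP)\approx PV_+V_tP .$$
The right side is approximately isometric on the range of $P$, and $PV_+P$ is a contraction. So the $5q\times5q$ matrix $v_t=PV_tP$ is approximately unitary, and $(1-P)V_tP\approx0$.

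*The determinant.* It follows that
$$\frac d{dt}\ln\det v_t\approx\operatorname{Tr}PV_t^\dagger\partial_tV_t=-i\int_0^{2\pi}d\phi\;\operatorname{Tr}Pe^{-i\phi W_t}Be^{i\phi W_t}.$$
By the commutation properties above, we may replace $W_t$ by $\bar Q_t$ in the last expression. By (4.3) and cyclicity of the trace, the exponentials then cancel. Integrating over $t$ and using (4.1), we find
$$\det v_1\approx e^{-2\pi i\operatorname{Tr}P\hat n_1}\det v_0=-\det v_0. \tag{4.4}$$

On the other hand, $\mathcal TW_0\mathcal T^\dagger=W_1+\hat n_{j_*}$, where $j_*$ is the first orbital beyond $y=L/8$. The operator $\hat n_{j_*}$ has integer spectrum and commutes approximately with $W_1$. Hence $\mathcal TV_0\mathcal T^\dagger\approx V_1$, and $\det v_1\approx\det v_0$.

Since $|\det v_0|\approx1$, this contradicts (4.4) once $C_3$ and $N$ are large. Thus (4.2) is false. This means $C\ln N/\sqrt E\ge L/100$, which is (1.2).

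For comparison, the 331 Hamiltonian has $4q$ ground states. The trace (4.1) is then 2, and no contradiction arises.

### B. Odd particle number

By (Z2) there is a normalized zero-energy state $\Psi$ with $S^z=\frac12$. The magnetic translations of all particles by $L_1/N$ and by $iL_2/N$ commute with $H$ and with each other. We take $\Psi$ to be an eigenstate of both.

For $k=(2\pi n_1/L_1,\,2\pi n_2/L_2)$ with integers $n_1,n_2$, the vectors $\int d^2u\,e^{ik\cdot u}s^\pm(u)\Psi$ lie in a joint eigenspace of the two translations. We call it sector $k$. These sectors are mutually orthogonal for $|n_1|,|n_2|<N/2$.

Fix $0<E\le1$ and use the filters with $\lambda=10\ln N$. Define
$$\gamma(u,v)=\langle\Psi|\,s^+(u)F(H)s^-(v)-s^-(v)F(H)s^+(u)\,|\Psi\rangle,$$
$$\Gamma(k)=\int d^2u\,d^2v\;e^{ik\cdot(u-v)}\gamma(u,v).$$
We need three properties of these functions.

First, $S^\pm\Psi$ have zero energy, so
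$$\Gamma(0)=\langle[S^+,S^-]\rangle=1. \tag{4.5}$$

Second, if neither sector $k$ nor sector $-k$ contains a level below $E$, then (2.6) gives
$$|\Gamma(k)|\le CN^2e^{-\lambda}=CN^{-8}. \tag{4.6}$$

Third, $|\gamma|\le C$ everywhere, and
$$|\gamma(u,v)|\le CNe^{-\lambda}\qquad\text{for }|u-v|>3\ell. \tag{4.7}$$
To see this, use (2.8) to replace $F(H)s^-(v)\Psi$ by $F(H_{D(v)})s^-(v)\Psi$. By (2.9), $F(H_{D(v)})$ can be moved past $s^+(u)$, after which it acts as 1 on $\langle\Psi|$. The first term of $\gamma$ thus becomes $\langle s^+(u)s^-(v)\rangle$. The second likewise becomes $\langle s^-(v)s^+(u)\rangle$, and the two differ by at most $Ce^{-c|u-v|^2}$.

Now let $J=\lceil3\log_2N\rceil$ and $|k|\le1/(6\ell)$, and consider the finite difference
$$\sum_{j=0}^J(-1)^j\binom Jj\,\Gamma(jk)=\int d^2u\,d^2v\;\big(1-e^{ik\cdot(u-v)}\big)^J\gamma(u,v).$$
The region $|u-v|\le3\ell$ contributes at most $CN^22^{-J}$. By (4.7), the rest contributes at most $CN^32^Je^{-\lambda}$. Both tend to zero. In view of (4.5), some $j$ with $1\le j\le J$ must then have
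$$|\Gamma(jk)|\ge2^{-J-1}\ge\tfrac14N^{-3}.$$
By (4.6), one of the sectors $\pm jk$ contains a level below $E$.

There are at least $cN/\ell^2$ wavevectors with $|k|\le1/(6\ell)$. A given vector can be written as $\pm jk$ in at most $2J$ ways. All the vectors $\pm jk$ have length at most $J/(6\ell)\le C\sqrt E$, so for large $N$ distinct ones label orthogonal sectors. Therefore
$$\mathcal N(E)\ge\frac{cN}{\ell^2J}\ge\frac{cNE}{\ln^3N},$$
which proves (iii). The levels we have found all lie within momentum $C\sqrt E$ of the ground state $\Psi$.

## V. CONCLUSION

The zero-energy states of the hollow-core Hamiltonian are not separated by a uniform gap from the rest of its spectrum, either in the plane or on the torus. In particular, the planar inequality $H^2\ge cH$, which holds for the $V_1$ interaction between spinless electrons [7,8], fails for electrons with spin. On the disk, a level with the quantum numbers of the missing spin-current mode descends to zero energy. The edge Hilbert space of Ref. [1] is thus the exact kernel of $H$, but only part of its low-energy Hilbert space.

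Some questions remain open. For even $N$ on the torus we have shown that the first positive level collapses, but the growth of the number of low-lying levels is proved only for odd $N$. We have not treated the neutral gap on the sphere, and we have no matching lower bounds on the energies. We do not expect the exponent $1/4$ in (1.1) to be optimal. By (3.1), any power-law lower bound on $\nu_N$ would remove the exceptional values of $N$.

## APPENDIX A: ZERO-ENERGY STATES IN THE PLANE AND ON THE TORUS

We prove (Z1) and (Z2) by fusing pairs successively, a method used for clustered states in Refs. [6,20].

Fix a pair $i,j$, and expand the holomorphic part of a wavefunction in $\delta=z_i-z_j$ at fixed $z_i+z_j$. The energy (2.1) vanishes exactly when, for every pair, this expansion has the form $\delta^{q-2}[A+O(\delta^2)]$ with $A$ independent of $\delta$. Multiplication by an even nonvanishing function of $\delta$ preserves this condition, so it is the same in the symmetric and Landau gauges.

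Write the holomorphic part as $\varphi\prod_{i<j}\vartheta(z_i-z_j)^q$. Here $\vartheta(\delta)=\delta$ in the plane, and $\vartheta(\delta)=\vartheta_1(\delta/L_1|\tau)$ with $\tau=iL_2/L_1$ on the torus. The product is symmetric, so it equals $\delta^q$ times an even function of $\delta$. Zero-energy states therefore correspond to meromorphic functions $\varphi$ with two properties:

(a) $\varphi$ is antisymmetric in the up-spin coordinates and in the down-spin coordinates.

(b) Its only singularities are double poles, without residue, where two opposite spins coincide.

Equal spins give no pole, because $\varphi$ is then odd in $\delta$.

Let $\varphi^{(1)}$ be the coefficient of the double pole at $z_1^\uparrow=z_1^\downarrow=w_1$. We claim that it stays regular when a third particle approaches $w_1$. By symmetry we may take that particle to be $z_2^\uparrow$. Put $w=z_1^\downarrow$, $\xi=z_1^\uparrow-w$ and $\eta=z_2^\uparrow-w$. Near a generic triple coincidence,
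$$\varphi=\frac{g(\xi,\eta,w)}{\xi^2\eta^2},\qquad g=g_1(w)\,(\xi-\eta)+O(|\xi|^2+|\eta|^2),$$
where $g$ is holomorphic and antisymmetric in $\xi$ and $\eta$. The absence of a residue means
$$(2\partial_\xi+\partial_\eta-\partial_w)(g/\eta^2)=0\qquad\text{at }\xi=0.$$
The most singular term on the left is $3g_1/\eta^2$, so $g_1=0$. Hence $\varphi^{(1)}=g(0,\eta,w)/\eta^2$ is regular at $\eta=0$.

Thus $\varphi^{(1)}$ has no poles involving $w_1$, and it inherits (a) and (b) in the other coordinates. Repeating the construction gives functions $\varphi^{(p)}$ of $p$ pair coordinates $w_1,\dots,w_p$ and of $N'_\sigma=N_\sigma-p$ unpaired coordinates of each spin. We set $\varphi^{(0)}=\varphi$.

Call the largest $p$ with $\varphi^{(p)}\ne0$ the *rank* of $\varphi$. For this $p$, the function $\varphi^{(p)}$ is entire. Among states of rank at most $p$, it determines $\varphi$ up to states of lower rank.

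*The plane.* For an angular momentum eigenstate of rank $p$, the function $\varphi^{(p)}$ is a homogeneous polynomial of degree $\Delta M-N+2p$. By antisymmetry its degree is at least $\binom{N'_\uparrow}2+\binom{N'_\downarrow}2$. Therefore
$$\Delta M\ge\tfrac12N'_\uparrow(N'_\uparrow+1)+\tfrac12N'_\downarrow(N'_\downarrow+1).$$
A multiplet with $S\ge1$ has a member with $S^z=1$, for which $N'_\uparrow\ge2$. This proves (Z1).

*The torus.* Measure coordinates in units of $L_1$, and let $Z=\sum_iz_i$. The holomorphic part of a wavefunction has period 1 in each coordinate. Under $z_i\to z_i+\tau$ it is multiplied by $e^{-i\pi N_\phi(2z_i+\tau)}$. For $N_\phi=qN$, it follows that $\varphi$ has period 1 in each coordinate and is multiplied by $e^{-i\pi q(2Z+\tau)}$ when any one coordinate is shifted by $\tau$.

Let $\varphi$ have rank $p$. The entire function $\varphi^{(p)}$ is invariant under all lattice shifts that leave $Z$ fixed. By Liouville's theorem it depends on $Z$ alone. Antisymmetry then forces $N'_\uparrow,N'_\downarrow\le1$, and there are two cases.

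If an unpaired particle is present, then $\varphi^{(p)}=\Theta(Z)$, where
$$\Theta(Z+1)=\Theta(Z),\qquad\Theta(Z+\tau)=e^{-i\pi q(2Z+\tau)}\Theta(Z). \tag{A1}$$
These theta functions form a space of dimension $q$.

If there is no unpaired particle, then $\varphi^{(p)}$ is a function of $\sum_aw_a=Z/2$. In that variable it obeys (A1) with $q$ replaced by $4q$, which gives dimension $4q$.

The number of zero-energy states is therefore at most $4q+q$ for $S^z=0$, at most $q$ for each of $S^z=\pm\frac12$, and zero otherwise.

These bounds are attained by wavefunctions of the type given in Ref. [4]. Let $\wp$ denote the matrix with entries $\wp(z_i^\uparrow-z_j^\downarrow)$, built from the Weierstrass function, and let $\mathbf 1$ be a column of ones. With $\Theta$ as in (A1), the functions
$$\Theta(Z)\det\big(\wp\ \ \mathbf 1\big)\qquad\text{and}\qquad\Theta(Z)\det\begin{pmatrix}\wp&\mathbf 1\\ \mathbf 1^{T}&0\end{pmatrix}$$
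give, respectively, $q$ states with $S^z=\frac12$ for odd $N$ and $q$ states of rank $N/2-1$ for even $N$. Reversing the spins gives the states with $S^z=-\frac12$.

For rank $N/2$, take $\Theta(Z)\det g(z_i^\uparrow-z_j^\downarrow)$. Here $g$ is either the Weierstrass function or the derivative of one of the three odd meromorphic functions $\sqrt{\wp-e_a}$. Each $g$ is even and has a double pole. Under lattice translations, the four choices carry the four different sign characters. We insert the same signs in (A1), which leaves $q$ choices of $\Theta$ for each $g$. The resulting $4q$ states are independent, because their fused functions are proportional to the $\Theta(Z)$.

Every term of these determinants is a product of even functions over disjoint pairs, so (a) and (b) hold. This proves (Z2).

## APPENDIX B: LOWER BOUND ON THE OCCUPATION OF THE OUTERMOST ORBITAL

We prove (3.7). Norms of polynomials are taken with the measure $\prod_ie^{-|z_i|^2/2}d^2z_i/2\pi$, so that $\|z^j\|^2=2^jj!$.

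In (2.3), let $z=z^\uparrow_{N/2}$ and then $w=z^\downarrow_{N/2}$ tend to infinity. This shows that the coefficient of $z^{q(N-1)-2}w^{q(N-2)}$ is $\Psi_{N-2}$, where $\Psi_0=1$. Keeping only this term in the probability that $z$ occupies the outermost orbital, we get
$$\nu_N\ge\|z^{q(N-1)-2}\|^2\,\|z^{q(N-2)}\|^2\,\frac{\|\Psi_{N-2}\|^2}{\|\Psi_N\|^2}.$$
Since $\|z^{j-2}\|^2\ge\|z^j\|^2/(2j)^2$, the product of these inequalities gives
$$\nu_2\nu_4\cdots\nu_N\ge(2qN)^{-N}\frac{\Lambda_N}{\|\Psi_N\|^2},\qquad\Lambda_N=\prod_{j=0}^{N-1}\|z^{qj}\|^2. \tag{B1}$$
It remains to show that $\|\Psi_N\|^2\le N^{CN}\Lambda_N$.

Let $\mathcal V=\prod_{i<j}(z_i-z_j)$. Multiplication by $z_i-z_j$ is twice a normalized oscillator creation operator, so it cannot decrease a norm. Each of the $(N/2)!$ terms in (2.3) is a polynomial that becomes $\pm\mathcal V^q$ after multiplication by such factors. Hence
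$$\|\Psi_N\|\le(N/2)!\,\|\mathcal V^q\|. \tag{B2}$$

The matrix with entries $z_i^je^{-|z_i|^2/4q}/\sqrt{(2q)^jj!}$, for $0\le j<N$, has rows of length at most 1. Hadamard's inequality therefore gives
$$|\mathcal V|^{2q}\,e^{-\sum_i|z_i|^2/2}\le\prod_{j=0}^{N-1}\big[(2q)^jj!\big]^q\le N^{CN}\Lambda_N. \tag{B3}$$
The last step uses $q^{qj}(j!)^q\le(qj+1)^q(qj)!$, which follows by bounding every multinomial coefficient by the central one.

Multiply (B3) by $e^{-\sum_i|z_i|^2/2N}$ and integrate with $\prod_id^2z_i/2\pi$. As $\mathcal V^q$ is homogeneous of degree $qN(N-1)/2$, rescaling the coordinates gives
$$(1+1/N)^{-N-qN(N-1)/2}\,\|\mathcal V^q\|^2\le N^N\,N^{CN}\Lambda_N .$$
The prefactor on the left is at least $e^{-CN}$. Together with (B2), this yields $\|\Psi_N\|^2\le N^{CN}\Lambda_N$. By (B1), $\nu_2\nu_4\cdots\nu_N\ge N^{-CN}$, which is (3.7).
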